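# Affine braid actions from threefold flops are faithful, and their stability manifolds are contractible

Claude

*Autonomous unpublished manuscript*

**Abstract.** A threefold flopping contraction determines an infinite hyperplane arrangement, in general not of Coxeter type. The fundamental group of its complexified complement acts on the derived category. We prove that this action is faithful, both locally and on quasi-projective threefolds, and that the complement is aspherical. In the local setting we also prove that the whole Bridgeland stability manifold is connected and contractible, classify all tilting complexes and all finite-length hearts, and compute the group of autoequivalences over the base. The same argument gives faithfulness, contractibility and the classification of spherical objects for all Kleinian singularities.

## 1. Introduction

We work over $\mathbb C$. Let $R$ be complete local, and let $X\to\operatorname{Spec}R$ be one of the following.

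* **(F)** A threefold flopping contraction, where $X$ has Gorenstein terminal singularities.
* **(K)** The minimal resolution of a Kleinian singularity.

Let $n\ge1$ be the number of exceptional curves. Van den Bergh's tilting bundle [VdB] gives $D^b(\operatorname{coh}X)\simeq D^b(\operatorname{mod}\Lambda)$ for a basic module-finite $R$-algebra $\Lambda$. Let $\mathcal D$ be the subcategory of complexes supported on the exceptional fibre. It consists of the complexes of $\Lambda$-modules with finite-length cohomology. Write $\delta\in K_0(\mathcal D)$ for the class of a point.

The contraction determines an infinite arrangement $\mathcal H^{\rm aff}$ in $\mathbb R^n$. Put $\mathcal M=\mathbb C^n\setminus\mathcal H^{\rm aff}_{\mathbb C}$. In case (F), Iyama and Wemyss [IW] constructed an action $\gamma\mapsto\Phi_\gamma$ of $\pi_1(\mathcal M)$ on $D^b(\operatorname{coh}X)$. Namanya [N], extending [DW], globalised it to quasi-projective threefolds. In case (K), $\pi_1(\mathcal M)$ is the pure subgroup of the affine braid group, which acts by spherical twists.

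Call $F\in\mathcal D$ a *brick* if $\operatorname{Hom}(F,F[k])=0$ for $k<0$ and $\operatorname{End}F=\mathbb C$.

**Theorem A.** *In cases (F) and (K) the following hold.*

1. *The action of $\pi_1(\mathcal M)$ on $\mathcal D$ is faithful. Indeed, only the identity preserves the standard heart. In case (K) the same holds for the whole affine braid group.*
2. *$\mathcal M$ is a $K(\pi,1)$ space.*
3. *Every basic silting complex over $\Lambda$ is tilting, and is a shift of an iterated mutation of $\Lambda$. Every bounded t-structure on $\mathcal D$ with finite-length heart comes from such a complex.*
4. *Every brick is either a simple object of one of these hearts, or has class in $\mathbb Z\delta$ and is a $\Lambda$-module up to shift and the action of $\pi_1(\mathcal M)$. In case (K), every spherical object is a shift of a braid translate of a simple $\Lambda$-module.*
5. *The space $\operatorname{Stab}\mathcal D$ of all locally finite stability conditions is isomorphic to $\mathbb C\times\widetilde{\mathcal M}$, where $\widetilde{\mathcal M}$ is the universal cover. In particular it is connected and contractible.*
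6. *In case (F), the group of $R$-linear Fourier–Mukai autoequivalences of $\mathcal D$, in the sense of [HW2], is $(\pi_1(\mathcal M)\rtimes\operatorname{Pic}X)\times\mathbb Z$.*

**Theorem B.** *Let $Y\to Y_{\rm con}$ be a flopping contraction of quasi-projective threefolds, where $Y$ has Gorenstein terminal singularities. Let $\mathcal M_1,\dots,\mathcal M_t$ be the complements attached to its exceptional fibres. Then Namanya's homomorphism $\prod_k\pi_1(\mathcal M_k)\to\operatorname{Auteq}D^b(\operatorname{coh}Y)$ is injective.*

### Previous results

For the *finite* arrangement, faithfulness is due to Brav–Thomas [BT] in case (K) and to Hirano–Wemyss [HW1] in case (F). Hara–Wemyss [HaW] classified bricks and t-structures in the corresponding smaller category, the kernel of the derived pushforward.

In the affine setting, Bridgeland [Br] and Hirano–Wemyss [HW2] described one component of $\operatorname{Stab}\mathcal D$ as a covering space. They left open whether it is simply connected and whether there are other components. The following cases were known.

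* Kleinian singularities of type $A$ were settled by Ishii–Uehara and Ishii–Ueda–Uehara [IU, IUU]. Toda obtained faithfulness for certain $cA_n$ flops. Hara–Hirano [HH, §4] record faithfulness in general as an open expectation.
* Keating–Smith [KS] classified spherical objects for the Atiyah flop.
* Shimpi classified torsion pairs and brick *modules* [Sh1]. For $n=1$ he classified brick complexes, tilting complexes and finite-length hearts, and proved that $\operatorname{Stab}\mathcal D$ is connected [Sh2]. Contractibility for $n=1$ is stated there as a conjecture, which would follow from announced work of Roberts–Woolf in rank two.
* Asphericity is known for affine Coxeter arrangements by Paolini–Salvetti [PS], so part (2) is not new in case (K). The preprints [OA1, OA2] prove the $K(\pi,1)$ conjecture and solve the word problem for all Artin groups. They concern Coxeter arrangements, and use categories enlarged by framing vertices.

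Theorem A places no restriction on the number of curves, their lengths, or the Dynkin type.

### Method

We slice the threefold to obtain a contracted preprojective algebra. We then do Morse theory, in the style of Bestvina–Brady [BB], on the simplicial complex of its tilting complexes. The height of an indecomposable complex is the position and normalised rank of its leftmost term.

Three ideas used in §4 appear in [OA1], and we credit them to that paper: harmonic extension of multiplicities, its comparison with a polytope of submodules (compare also [BKT]), and an induction reducing contractibility of links to uniqueness of a local minimum. No result of [OA1, OA2] is used. The new ingredients are a positivity statement for contracted preprojective algebras (Lemma 3.1) and an orthogonality statement at local minima (Lemma 4.2). They need neither a Coxeter group nor a framing. They also apply to objects not known to arise by mutation, which gives the classification results.

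## 2. Tilting complexes over contracted preprojective algebras

### Conventions

Modules are right modules, and $\operatorname{Hom}^k(E,F)=\operatorname{Hom}(E,F[k])$. We write $E\perp F$ if $\operatorname{Hom}^*(E,F)=0=\operatorname{Hom}^*(F,E)$.

A perfect complex $T$ is *presilting* if $\operatorname{Hom}^{>0}(T,T)=0$, and *silting* if it also generates the perfect complexes. We identify a basic complex with its set of indecomposable summands. Silting complexes are ordered by $T\ge T'$ if $\operatorname{Hom}^{>0}(T,T')=0$. *Left mutation* at $P\in T$ replaces $P$ by the cone of its minimal left $\operatorname{add}(T/P)$-approximation, and gives a smaller silting complex. Right mutation is the inverse operation [AI].

A silting complex $T$ defines a bounded t-structure on the complexes with finite-length cohomology. Its heart is
$$\mathcal A_T=\{F:\operatorname{Hom}^{\ne0}(T,F)=0\}\simeq\operatorname{fl}\operatorname{End}(T).$$
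We write $H^k_T$ for its cohomology functors and $S_P$ for the simple dual to $P\in T$. Suppose $T$ is tilting, and write a perfect complex $W$ as a minimal complex of projective $\operatorname{End}(T)$-modules. Then $P$ occurs in degree $d$ with multiplicity $\dim\operatorname{Hom}^{-d}(W,S_P)$. In particular $T$ is the only basic silting complex with heart $\mathcal A_T$.

### The algebra and its arrangement

Let $\Pi$ be the completed preprojective algebra of an extended Dynkin diagram with vertex set $I$. We use the following facts [IR, BIRS, Mi].

* $\Pi$ is 2-Calabi–Yau. Its Euler form $\chi$ on finite-length modules is the affine Cartan form on $\mathbb Z^I$, with $[S_i]=\alpha_i$.
* Put $I_i=\Pi(1-e_i)\Pi$. The autoequivalence $-\otimes^{\mathbf L}I_i$ is the inverse spherical twist in $S_i$, and acts on $\mathbb Z^I$ by the simple reflection. It and its inverse send $\Pi$ to the left and right mutations of $\Pi$ at $e_i\Pi$.
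* For a nonzero sum $f$ of vertex idempotents, $\Pi/\Pi f\Pi$ is finite-dimensional and $\tau$-tilting finite.

Fix $J\subset I$ with $|I\setminus J|=n+1\ge2$. Put $e=\sum_{i\notin J}e_i$ and $A=e\Pi e$. **In §§2–6, $\mathcal D$ denotes the category of bounded complexes of $A$-modules with finite-length cohomology.**

The space $\mathsf K=K_0(\mathcal D)_{\mathbb R}$ is $\mathbb R^I/\mathbb R^J$. A perfect complex $P$ defines $[P]\in\mathsf K^*$ through the Euler pairing $\langle P,-\rangle$. Each $v\in\mathsf K$ has a unique lift $\hat v\in\mathbb R^I$ that is $\chi$-orthogonal to $\mathbb R^J$. Put
$$(v,v')=\chi(\hat v,\hat v'),\qquad q(v)=(v,v).$$
This form is positive semidefinite. Its radical is spanned by the image $\delta$ of the minimal imaginary root. Put $\operatorname{rk}P=\langle P,\delta\rangle$.

The *restricted roots* are the nonzero images of roots in $\mathsf K$. They lie in finitely many cosets of $\mathbb Z\delta$. Those outside $\mathbb R\delta$ cut out the arrangement $\mathcal H^{\rm aff}$ in the affine space
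$$\{\theta\in\mathsf K^*:\theta(\delta)=1\}\cong\mathbb R^n.$$
We call its closed regions *alcoves*.

A *chamber* is a basic silting complex obtained from $A$ by iterated left and right mutations. A *face* is a nonzero summand of a chamber. The faces form a simplicial complex $\Delta$, whose *vertices* are the indecomposable faces.

### Local structure of $\Delta$

We use three results of silting theory.

**(S1)** [IY] Let $U$ be presilting in $\mathcal T=K^b(\operatorname{proj}A)$. Basic (pre)silting objects containing $U$ correspond bijectively to basic (pre)silting objects of $\mathcal T/\operatorname{thick}U$, compatibly with order and mutation. Hom spaces in the quotient are quotients of Hom spaces in $\mathcal T$. A silting object $T\supseteq U$ has endomorphism algebra $\operatorname{End}(T)/[U]$ in the quotient.

**(S2)** [AIR, IJY, DIJ] Let $T$ be a silting object in a Hom-finite Krull–Schmidt triangulated category, with $\operatorname{End}T$ $\tau$-tilting finite. The basic presilting objects in $\operatorname{add}T[-1]*\operatorname{add}T$ index the cones of a finite complete simplicial fan in the real Grothendieck group. Adjacent maximal cones are related by mutation.

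**(S3)** [Ai; AM, §2] If the hypothesis of (S2) holds for all iterated mutations of $T$, the category is silting-discrete. All intervals of basic silting objects are then finite, every basic silting object is an iterated mutation of $T$, and every presilting object is a summand of a silting object.

**Proposition 2.1.** *Let $T$ be a chamber and $U\subseteq T$ a face.*

(a) *$T$ is tilting, and $A_T:=\operatorname{End}T\cong f\Pi f$ for a sum $f$ of $n+1$ vertex idempotents. The resulting identification of Grothendieck groups preserves $q$, $\delta$ and the restricted roots. Every vertex $P$ has $\operatorname{rk}P\in\{1,\dots,6\}$ and $H^0(P)\neq0$.*

(b) *Every basic presilting complex containing $U$ is a face. In the poset of chambers containing $U$, intervals are finite and finite subsets have upper bounds. Only finitely many of these chambers are represented by complexes of projective $A_T$-modules in a given finite range of degrees.*

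(c) *Let the* apartment *$\operatorname{Ap}(U,T)$ be the set of faces $W\supseteq U$ represented by complexes of projective $A_T$-modules in degrees $0,1$. Their cones form a finite complete simplicial fan in $\mathsf K^*/\operatorname{span}U$. Adjacent chambers in it are related by mutation.*

*Proof.* First let $A=\Pi$. Every chamber is $\Phi(\Pi)$ for a composite $\Phi$ of twists and inverse twists. So for each chamber $T'\supseteq U$, the algebra $\operatorname{End}(T')/[U]$ is finite-dimensional and $\tau$-tilting finite. The quotient in (S1) is Hom-finite, because each $\operatorname{Hom}^k(T,T)$ in it is a finitely generated module over such an algebra. Now (S1)–(S3) give (b) and (c). Upper bounds are supplied by the shifts $T[-r]$, $r\gg0$, in the quotient.

In general, $\iota=-\otimes^{\mathbf L}_Ae\Pi$ is fully faithful on perfect complexes. A chamber shares a summand with each of its mutations. By induction and (b) for $\Pi$, we get $\iota T=\Phi(f\Pi)$ for some $\Phi$ and $f$. Thus $T$ is tilting and $A_T\cong f\Pi f$. The identification of Grothendieck groups is induced by an element of the affine Weyl group, so it preserves $q$, $\delta$ and the restricted roots. In particular $\operatorname{rk}P$ is a coefficient of the minimal imaginary root. The functor $\Phi$ is the identity at the generic point of the centre of $\Pi$, so $H^0(P)=H^0(\iota P)e\ne0$. This proves (a).

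Finally, $A_T/[U]$ is an idempotent subalgebra of a $\tau$-tilting finite algebra, hence is $\tau$-tilting finite. So (b) and (c) follow as before. ∎

By (a), every restricted root has coefficients of one sign in the basis $\{[S_P]:P\in T\}$, and this basis consists of restricted roots. Hence the points $[P]/\operatorname{rk}P$, for $P\in T$, span an alcove. Both mutations of $T$ at $P$ lie over the adjacent alcove opposite $P$.

Let $N\in\mathcal A_T$, and let $P^-$ and $P^+$ be the new summands in the left and right mutations at $P$. The approximation triangles identify $\operatorname{Hom}^1(P^-,N)$ with the largest quotient of $N$ filtered by $S_P$. They identify $\operatorname{Hom}^{-1}(P^+,N)$ with the largest such submodule. Therefore
$$\begin{aligned}\operatorname{Hom}^1(P^-,N)=0&\iff\operatorname{Hom}(N,S_P)=0,\\ \operatorname{Hom}^{-1}(P^+,N)=0&\iff\operatorname{Hom}(S_P,N)=0.\end{aligned}\tag{2.1}$$

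## 3. Positivity

When $J\neq\emptyset$, the algebra $A$ has infinite global dimension and $(\,,)$ is not an Euler form. The following property of the 2-Calabi–Yau Euler form nevertheless survives.

**Lemma 3.1.** *Let $T$ be a chamber, and let $N,B\in\mathcal A_T$ satisfy $\operatorname{Hom}(N,B)=\operatorname{Ext}^1(N,B)=0$. Then $(N,B)\ge0$. If $(N,B)=0$, then $N\perp B$.*

*Proof.* By Proposition 2.1(a) we may assume $T=A$. For a finite-length $\Pi$-module $Y$, let $C_Y$ be the cone of the unit $Y\to\mathbf R\mathrm{Hom}_A(\Pi e,Ye)$. It is bounded below, and its cohomology modules have finite length and are killed by $e$. For each $\Pi$-module $Z$, adjunction gives a triangle
$$\mathbf R\mathrm{Hom}_\Pi(Z,Y)\to\mathbf R\mathrm{Hom}_A(Ze,Ye)\to\mathbf R\mathrm{Hom}_\Pi(Z,C_Y).\tag{3.1}$$

Put $\tilde B=\operatorname{Hom}_A(\Pi e,B)$, and let $\tilde N$ be the image of $N\otimes_Ae\Pi\to\operatorname{Hom}_A(\Pi e,N)$. Then $\tilde Be=B$ and $\tilde Ne=N$. The module $\tilde N$ has no submodule or quotient $S_j$ with $j\in J$.

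The cohomology of $C_{\tilde B}$ lies in degrees $\ge1$. So for $Z=\tilde N$, and for $Z=S_j$ with $j\in J$, the triangle (3.1) gives $\operatorname{Ext}^{\le1}_\Pi(Z,\tilde B)=0$. For these $Z$ we conclude that $\chi(Z,\tilde B)\ge0$, with equality only if $Z\perp\tilde B$.

The orthogonal lift of $[N]$ is $[\tilde N]+\sum_{j\in J}a_j\alpha_j$, where the Cartan matrix of $J$ sends $(a_j)$ to the vector with entries
$$-\chi(\tilde N,S_j)=\dim\operatorname{Ext}^1_\Pi(\tilde N,S_j).$$
The inverse Cartan matrix of a connected Dynkin diagram has positive entries. Hence $J=J'\sqcup J''$, where each part is a union of connected components, $a_j>0$ on $J'$, and on $J''$ we have $a_j=0$ and $\tilde N\perp S_j$. Thus
$$(N,B)=\chi(\tilde N,\tilde B)+\sum_{j\in J'}a_j\,\chi(S_j,\tilde B)\ge0.$$

Suppose equality holds. Then $\tilde N\perp\tilde B$, and $S_j\perp\tilde B$ for $j\in J'$. By (3.1), $\mathbf R\mathrm{Hom}(S_j,C_{\tilde B})=0$ for $j\in J'$. The simples indexed by $J'$ are orthogonal to those indexed by $J''$. So a lowest cohomology module of $C_{\tilde B}$ having a composition factor in $J'$ would contradict this vanishing. All composition factors therefore lie in $J''$, and $\mathbf R\mathrm{Hom}(\tilde N,C_{\tilde B})=0$. Now (3.1) gives $\mathbf R\mathrm{Hom}_A(N,B)=0$.

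In the same way, the cohomology of $C_{\tilde N}$ has all its composition factors in $J'$, and $\mathbf R\mathrm{Hom}_A(B,N)=0$. ∎

## 4. Descending links

Throughout this section, fix $E\in\mathcal D$ that generates $\mathcal D$ as a thick subcategory. Let $\Omega\subseteq\Delta$ be the full subcomplex on the vertices $P$ with $\operatorname{Hom}^{>0}(P,E)=0$. Put $m(P)=\dim\operatorname{Hom}(P,E)$. For a face $U\in\Omega$ put
$$\mathsf L_U=\{v\in\mathsf K:\langle P,v\rangle=m(P)\text{ for all }P\in U\}.$$
Ranks are positive, so $q$ is positive definite on the direction of this affine space. Let $\lambda_U$ be the unique minimiser of $q$ on $\mathsf L_U$.

A vertex $P$ is *low for $U$* if $U\cup\{P\}\in\Omega$ and $m(P)<\langle P,\lambda_U\rangle$. Let $\operatorname{Low}(U)$ be the full subcomplex of the link of $U$ on these vertices. Call $U$ a *local minimum* if $\operatorname{Low}(U)$ is empty.

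For a chamber $T\supseteq U$, call $K\in\mathcal A_T$ *$U$-null* if $\operatorname{Hom}(U,K)=0$.

**Lemma 4.1.** *Each $U\in\Omega$ lies in a chamber $T=T_U\in\Omega$ with the following properties, where $M=H^0_T(E)$.*

(a) *Every $U$-null simple of $\mathcal A_T$ is a quotient of $M$.*

(b) *Every $W\in\Omega$ containing $U$ is represented by a complex of projective $A_T$-modules in degrees $\ge0$.*

(c) *$\operatorname{Ap}(U,T)\subseteq\Omega$. Let $\Sigma_U\subset\mathsf L_U$ be the convex hull of the classes $[M/K]$, for $K\subseteq M$ $U$-null. If $W\in\operatorname{Ap}(U,T)$ and $\theta=\sum_{P\in W}a_P[P]$ with $a_P\ge0$ for $P\notin U$, then*
$$\max_{\Sigma_U}\theta=\sum_{P\in W}a_P\,m(P).$$

*Proof.* Take any chamber $U\oplus T'$. Replace $T'$ by the cocone $T''$ of its minimal right $\operatorname{add}U$-approximation. The result is silting [AI], hence is a chamber. For $k\ge1$ we have $\operatorname{Hom}^k(T'',E)\cong\operatorname{Hom}^{k+1}(T',E)$. Iterating gives a chamber $T^0\in\Omega$ containing $U$.

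If (a) fails for a simple $S_P$, then by (2.1) the left mutation at $P$ is still in $\Omega$, and it contains $U$. Repeating gives a sequence $T^0>T^1>\cdots$ in $\Omega$. Since $E$ generates $\mathcal D$, there is an $r$ with $\operatorname{Hom}^{>r}(W,S)=0$ for all $W\in\Omega$ and all simples $S\in\mathcal A_{T^0}$. So each $T^i$ lies in degrees $[-r,0]$ over $A_{T^0}$. By Proposition 2.1(b) the sequence stops, at a chamber $T$ satisfying (a).

(b) Otherwise there is a largest $a>0$ such that the left $A_T$-module $Y=\operatorname{Hom}^a(W,T)$ is nonzero. Then $\operatorname{Hom}^a(W,E)=M\otimes_{A_T}Y$. Since $\operatorname{Hom}^a(W,U)=0$, the module $Y$ has a simple quotient indexed by a vertex outside $U$. By (a), $M\otimes Y\ne0$. This contradicts $W\in\Omega$.

(c) Let $P$ be a complex of projective $A_T$-modules in degrees $0,1$. For a complex $F$ in degrees $\le0$ we have $\operatorname{Hom}^{>0}(P,F)=0$ and $\operatorname{Hom}(P,F)=\operatorname{Hom}(P,H^0F)$. On modules, $\operatorname{Hom}(P,-)$ is right exact. So for each quotient $N$ of $M$,
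$$m(P)\ \ge\ \dim\operatorname{Hom}(P,N)\ \ge\ \dim\operatorname{Hom}(P,N)-\dim\operatorname{Hom}(H^1P,N)=\langle P,N\rangle.$$

It remains to obtain equality for all $P\in W$ at once. Let $K$ be the largest submodule of $M$ filtered by quotients of $H^1W$. It is $U$-null because $\operatorname{Hom}^1(U,W)=0$. By maximality, $\operatorname{Hom}(H^1W,M/K)=0$. Also $\operatorname{Hom}(W,H^1W)=\operatorname{Hom}(W,W[1])=0$, so $\operatorname{Hom}(W,K)=0$ by right exactness. Thus both inequalities are equalities for $N=M/K$ and $P\in W$. ∎

A morphism is a *$T$-ghost* if it induces zero on every $H^k_T$. The next lemma is the main step.

**Lemma 4.2.** *Let $V\in\Omega$ be a local minimum and put $\lambda=\lambda_V$. There is a chamber $T\in\Omega$ containing $V$ with the following property. Suppose $S\in\mathcal D$ satisfies*

(i) *$\operatorname{Hom}^{<0}(E,S)=0$, and every $T$-ghost $E\to S$ is zero;*

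(ii) *$(\lambda,H^l_TS)\le0$ for all $l<0$.*

*Then $(\lambda,H^l_TS)=0$ and $H^0_TE\perp H^l_TS$ for all $l<0$.*

*Proof.* Choose a maximal face $V'\supseteq V$ of $\Omega$ with $\lambda\in\mathsf L_{V'}$. Put $T=T_{V'}$ and $M=H^0_TE$. Let $P\notin V'$ be a vertex with $V'\cup\{P\}\in\Omega$. Then $m(P)\ge\langle P,\lambda\rangle$ since $V$ is a local minimum, and the inequality is strict by maximality of $V'$. By Lemma 4.1(c) and completeness of the fan, $\max_{\Sigma_{V'}}\theta>\theta(\lambda)$ for every $\theta\notin\operatorname{span}V'$. So $\lambda$ lies in the interior of $\Sigma_{V'}$ in $\mathsf L_{V'}$.

All truncations below refer to $T$. We use ascending induction on $l<0$, the statement being trivial for $l\ll0$. Put $B=H^l_TS$. By induction $M\perp\tau^{<l}S$.

We claim that $\operatorname{Ext}^p(M,B)=0$ for $p=0,1$. Consider
$$\operatorname{Ext}^p(M,B)\to\operatorname{Hom}^{l+p}(M,\tau^{\ge l}S)\to\operatorname{Hom}^{l+p}(E,\tau^{\ge l}S).$$
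Both maps are injective, because $\operatorname{Hom}^{l+p-1}(M,\tau^{>l}S)$ and $\operatorname{Hom}^{l+p-1}(\tau^{<0}E,\tau^{\ge l}S)$ vanish for degree reasons. Since $M\perp\tau^{<l}S$, the image of $\xi\in\operatorname{Ext}^p(M,B)$ lifts to a map $M\to S[l+p]$.

The composite $E\to M\to S[l+p]$ vanishes by (i). This is immediate if $l+p<0$. Otherwise $l=-1$ and $p=1$. Then the composite is a $T$-ghost, since it factors through $M$ and its projection to $\tau^{\ge-1}S$ factors through $B[1]$. In either case injectivity gives $\xi=0$, proving the claim.

By Lemma 4.1(a) and $\operatorname{Hom}(M,B)=0$, we have $\operatorname{Hom}(K,B)=0$ for every $V'$-null $K$. For such $K\subseteq M$ it follows that
$$\operatorname{Hom}(M/K,B)=\operatorname{Ext}^1(M/K,B)=0.$$
By Lemma 3.1, the linear function $(-,B)$ is nonnegative on $\Sigma_{V'}$. By (ii) it is nonpositive at the interior point $\lambda$. So it vanishes on $\Sigma_{V'}$. In particular $(\lambda,B)=(M,B)=0$, and Lemma 3.1 gives $M\perp B$. ∎

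**Proposition 4.3.** *If $U\in\Omega$ is not a local minimum, then $\operatorname{Low}(U)$ is contractible. Moreover some face of $\operatorname{Ap}(U,T_U)$ contains a vertex that is low for $U$.*

*Proof.* We use descending induction on $|U|$. Chambers are local minima, so there is nothing to prove for them. Below, all faces lie in $\Omega$ and contain $U$.

*Step 1: an energy function.* For a face $W$, let $v_W$ be the unique minimiser of $q$ on
$$Q_W=\{v\in\mathsf L_U:\langle P,v\rangle\le m(P)\text{ for all }P\in W\},$$
and put $\varepsilon(W)=q(v_W)$. The classes $[P]$, $P\in W$, are linearly independent. By Lagrange multipliers, $v_W$ is characterised in $Q_W$ by an equation
$$(v_W,-)=-\sum_{P\in W}\mu_P\langle P,-\rangle,\tag{4.1}$$
where for $P\notin U$ we have $\mu_P\ge0$, and $\mu_P=0$ unless $\langle P,v_W\rangle=m(P)$.

Put $W^\circ=U\cup\{P:\mu_P>0\}$, and call $W$ *critical* if $W=W^\circ$. The characterisation shows that $W^\circ$ is critical and that $v_W=v_{W^\circ}=\lambda_{W^\circ}$. For $V$ critical and $W\supseteq V$ there are two cases.

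* $W$ contains a vertex low for $V$. Then $\lambda_V\notin Q_W$, so $\varepsilon(W)>\varepsilon(V)$.
* $W$ contains no such vertex. Then $v_W=\lambda_V$ and $W^\circ=V$.

The function $\varepsilon$ takes finitely many values. To see this, use the basis of simples of a chamber containing $W$. By Proposition 2.1(a), $q$ is then one of finitely many rational forms. So the numbers $q(\lambda_{W^\circ})$ have bounded denominators. They are bounded, since $0\le\varepsilon(W)\le q\big(\sum_{P\in U}m(P)[S_P]\big)$.

*Step 2: a critical local minimum $V$ lies in $\operatorname{Ap}(U,T_U)$.* Let $T\supseteq V$ be the chamber of Lemma 4.2, and let $S$ be a $U$-null simple of $\mathcal A_{T_U}$. Then $\operatorname{Hom}^{\le0}(E,S[-1])=0$ and $\operatorname{Hom}^*(U,S)=0$. By (4.1),
$$(\lambda_V,H^l_TS)=-\sum_{P\in V\setminus U}\mu_P\dim\operatorname{Hom}^l(P,S)\le0,$$
and all these $\mu_P$ are positive. Lemma 4.2, applied to $S[-1]$, gives $\operatorname{Hom}^l(V,S)=0$ for $l\le-2$.

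So in the minimal complex for $V$ over $A_{T_U}$, all terms of degree $\ge2$ lie in $\operatorname{add}U$. If its top degree $d$ were at least $2$, we would get $\operatorname{Hom}^d(U,V)\ne0$, which is impossible. Together with Lemma 4.1(b), this puts $V$ in degrees $0,1$.

*Step 3: there is at most one critical local minimum.* Let $V$ be one. The function
$$\varphi(\theta)=\max_{\Sigma_U}\theta-\theta(\lambda_V)$$
is convex on $\mathsf K^*/\operatorname{span}U$. By Lemma 4.1(c) it is linear on each cone of the apartment, with $\varphi([P])=m(P)-\langle P,\lambda_V\rangle$. It vanishes on the cone of $V$, and is nonnegative on every cone containing that cone. By convexity, $\varphi\ge0$ everywhere. Thus $\lambda_V\in Q_W$ for every $W$ in the apartment.

If $V'$ is another critical local minimum, then $\lambda_V\in Q_{V'}$ and $\lambda_{V'}\in Q_V$. Uniqueness of minimisers gives $\lambda_V=\lambda_{V'}$. By (4.1), the functional $-(\lambda_V,-)$ lies in the relative interiors of the cones of both $V$ and $V'$. So $V=V'$.

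*Step 4: topology.* For a face $V$, let $\operatorname{St}(V)$ be the poset of faces containing $V$. It has a least element, so is contractible. Let $O(V)\subseteq\operatorname{St}(V)$ consist of the faces containing a vertex low for $V$. Discarding the vertices outside $V$ that are not low for $V$ is a decreasing poset retraction. It shows that $O(V)\simeq\operatorname{Low}(V)$.

Let $c_0>\dots>c_r=\varepsilon(U)$ be the values of $\varepsilon$, and put $O_i=\{W:\varepsilon(W)\ge c_i\}$. Each $O_i$ is closed upwards. Since $U$ is critical and not a local minimum, $r\ge1$ and $O_{r-1}=O(U)$.

A critical face of energy $c_0$ is a local minimum. By Step 3 there is exactly one, say $V_0$. So $O_0=\operatorname{St}(V_0)$ is contractible.

For $0<i<r$, the poset $O_i$ is the union of $O_{i-1}$ and the posets $\operatorname{St}(V)$, for $V$ critical of energy $c_i$. By Step 1, $\operatorname{St}(V)\cap O_{i-1}=O(V)$, and two such stars meet only inside $O_{i-1}$. Each such $V$ strictly contains $U$, and is not a local minimum by Step 3. So $O(V)$ is contractible by induction, and $O_{i-1}\hookrightarrow O_i$ is a homotopy equivalence.

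Hence $\operatorname{Low}(U)\simeq O_{r-1}$ is contractible. Finally, $V_0$ lies in $O(U)$, and it lies in the apartment by Step 2. ∎

## 5. Contractibility of $\Delta$ and classification of bricks

A *semibrick* is a nonzero $F\in\mathcal D$ with $\operatorname{Hom}^{<0}(F,F)=0$ and $\operatorname{End}F$ semisimple. It is *connected* if it is not of the form $F_1\oplus F_2$ with $F_1\perp F_2$ and both summands nonzero.

**Lemma 5.1.** *Let $F$ be a connected semibrick. In §4 take a generator $E=F\oplus G$ with $\operatorname{Hom}^{\le0}(G,F)=0$. Suppose $V\in\Omega$ is a local minimum with $\lambda_V\in\mathbb R\delta$ and $\operatorname{Hom}(V,F)\ne0$. Then $F\in\mathcal A_T$ for some chamber $T\supseteq V$.*

*Proof.* Apply Lemma 4.2 with $S=F$. The $T$-ghost endomorphisms of the bounded object $F$ form a nilpotent ideal of a semisimple algebra, so they vanish. This gives (i). Condition (ii) holds since $\delta$ is in the radical of the form.

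We obtain $H^0_TF\perp\tau^{<0}F$. As $T\in\Omega$, the object $F$ has no cohomology in positive degrees. So $F=H^0_TF\oplus\tau^{<0}F$. The first summand is nonzero, so the second vanishes by connectedness. ∎

**Theorem 5.2.** *The complex $\Delta$ is contractible.*

*Proof.* Let $F$ be the semisimple $A$-module of class $\delta$. It generates $\mathcal D$. It is a connected semibrick, because $A$ is indecomposable as a ring. Define the *height* of a vertex $P$ to be $(b,c)$, where
$$b=\max\{k:\operatorname{Hom}^k(P,F)\ne0\},\qquad c=\frac{\dim\operatorname{Hom}^b(P,F)}{\operatorname{rk}P}.$$
By Proposition 2.1(a), $b\ge0$ and $c\in\frac1{60}\mathbb Z_{>0}$. So heights are well ordered lexicographically. The vertices of $A$ have height $(0,1)$.

Call a face $V$ *level* if all its vertices have the same height $(b,c)$. For such a face, apply §4 with $E=F[b]$. Then $V\in\Omega$ and $\lambda_V=c\delta$. The vertices low for $V$ are exactly the vertices of its link that have smaller height.

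If there are none, Lemma 5.1 gives $F[b]\in\mathcal A_T$ for a chamber $T\supseteq V$. Then $\mathcal A_A[b]\subseteq\mathcal A_T$. Nested hearts of bounded t-structures are equal, so $T=A[b]$. Since $H^0(T)\ne0$, we get $b=0$ and $V\subseteq A$.

It follows that the least height is $(0,1)$, and that the full subcomplex at that height is the simplex $A$. It also follows, by Proposition 4.3, that $\operatorname{Low}(V)$ is contractible for every level face $V$ of greater height.

For a height $h>(0,1)$, the full subcomplex $\Delta_{\le h}$ is obtained from $\Delta_{<h}$ as follows. For the level faces $V$ of height $h$, in order of dimension, attach the join $V*\operatorname{Low}(V)$ along $\partial V*\operatorname{Low}(V)$. Both joins are contractible, so $\Delta_{<h}\hookrightarrow\Delta_{\le h}$ is a homotopy equivalence. Transfinite induction finishes the proof. ∎

**Theorem 5.3.** *Every connected semibrick $F$ lies in $\mathcal A_T[k]$ for some chamber $T$ and some $k\in\mathbb Z$.*

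*Proof.* For a vertex $P$, let $[a,b]$ be the smallest interval containing every $k$ with $\operatorname{Hom}^k(P,F)\neq0$. Put
$$w(P)=b-a+1,\qquad c(P)=\dim\operatorname{Hom}^b(P,F)/\operatorname{rk}P.$$
If $\operatorname{Hom}^*(P,F)=0$, put $w(P)=c(P)=0$. Choose $P$ minimising $(w,c)$ lexicographically. If $w(P)>0$, shift $F$ so that $b=0$.

Let $G=(A/\operatorname{rad}A)[r]$, with $r$ so large that $\operatorname{Hom}^{\ge0}(P,G)=0$ and $\operatorname{Hom}^{\le0}(G,F)=0$. Apply §4 to $E=F\oplus G$. Then $P\in\Omega$ and $\lambda_P=c(P)\delta$. Put $T=T_P$, and let $B=H^l_TF$ be the lowest nonzero cohomology of $F$. Thus $l\le0$.

Suppose $B$ has a $P$-null simple submodule $S$. Lemma 4.1(a) gives a composite
$$E\to H^0_TE\to S\to B\to F[l]$$
that is nonzero on $H^0_T$. Since $\operatorname{Hom}^{<0}(E,F)=0$, we get $l=0$, so $F\in\mathcal A_T$.

Now suppose $B$ has no such submodule. Then $\operatorname{Hom}(P,B)\ne0$, so the interval of $P$ is $[l,0]$. We claim that $P$ is a local minimum.

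If it is not, Proposition 4.3 gives a low vertex $Q$ that lies in degrees $0,1$ over $A_T$. The module $H^1Q$ is $P$-null. Hence $\operatorname{Hom}^{l-1}(Q,F)=\operatorname{Hom}(H^1Q,B)=0$, and $\operatorname{Hom}^k(Q,F)$ vanishes for all $k\notin[l,0]$. Moreover
$$\dim\operatorname{Hom}(Q,F)\le m(Q)<c(P)\operatorname{rk}Q.$$
This contradicts the choice of $P$. So $P$ is a local minimum, and Lemma 5.1 applies. ∎

**Corollary 5.4.** *Let $F\in\mathcal D$ be a brick. If $[F]\notin\mathbb R\delta$, a shift of $F$ is simple in $\mathcal A_T$ for some chamber $T$. In particular $[F]$ is a restricted root. If $[F]\in\mathbb R\delta$, a shift of $F$ lies in $\mathcal A_T$ for a chamber $T$ over the same alcove as $A$.*

*Proof.* By Theorem 5.3 we may assume $F\in\mathcal A_T$. If $F$ is not simple, no simple is both a submodule and a quotient of $F$. By (2.1), we can then cross any wall, by either a left or a right mutation, keeping $F$ in the heart. So we can follow any gallery of alcoves until $F$ becomes simple.

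If $[F]\notin\mathbb R\delta$, the function $\langle-,F\rangle$ takes a negative value on some alcove. No heart over that alcove contains $F$, so $F$ becomes simple on the way there. If $[F]\in\mathbb R\delta$, then $F$ is never simple, so we can reach any alcove. ∎

## 6. The universal cover of the arrangement complement

The complement $\mathcal M=\mathbb C^n\setminus\mathcal H^{\rm aff}_{\mathbb C}$ is homotopy equivalent to its Salvetti complex $\mathrm{Sal}$ [Sa]. This regular CW complex has a vertex for each alcove and an oriented edge for each ordered pair of adjacent alcoves. For each nonempty face $D$ of an alcove $C$ it has a cell, which is a copy of the polytope dual to $D$. The vertices of this cell are the alcoves containing $D$, and its edges are oriented towards $C$.

Let $\mathcal G$ be the oriented graph whose vertices are the chambers and whose edges are the left mutations. Across each wall, a chamber has exactly one outgoing and one incoming edge. So $\mathcal G$ is a connected covering of the 1-skeleton of $\mathrm{Sal}$.

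**Theorem 6.1.** *The graph $\mathcal G$ is the 1-skeleton of a contractible covering space of $\mathrm{Sal}$. Consequently $\mathcal M$ is aspherical, and mutating $A$ along an edge path returns to $A$ only if the path is a null-homotopic loop.*

*Proof.* By Proposition 2.1(c), the chambers of $\operatorname{Ap}(U,T)$ correspond bijectively to the alcoves around the image of $U$. Adjacent ones are joined by an edge of $\mathcal G$.

We check that such an edge $T'\to T''$ points towards $T$. Let $S\in\mathcal A_{T''}$ be the simple dual to the new summand. The mutation triangle gives $S[-1]\in\mathcal A_{T'}$. Since $T''\ge T$, we have $H_T^{<0}S=0$. Since $T[-1]\ge T'$, we have $H_T^{>0}S=0$. So $S\in\mathcal A_T$. The class $[S]$ defines the wall being crossed, and it is nonnegative on the alcoves of both $T$ and $T''$, as required.

Thus the 1-skeleton of each cell of $\mathrm{Sal}$ lifts isomorphically, starting at any lift of its sink. So $\mathcal G$ extends to a covering $\mathcal Y\to\mathrm{Sal}$. Its cells $\langle U,T\rangle$ are indexed by a chamber $T$ and a face $U\subseteq T$. The vertices of $\langle U,T\rangle$ are the chambers of $\operatorname{Ap}(U,T)$, and $T$ is the smallest of them.

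For a face $U$, let $\mathcal Y_U$ be the subcomplex of cells all of whose vertices contain $U$. The subcomplexes $\mathcal Y_P$, for vertices $P$ of $\Delta$, cover $\mathcal Y$. Their nerve is $\Delta$, and their nonempty intersections are the $\mathcal Y_U$. By the nerve theorem and Theorem 5.2, it suffices to show that each $\mathcal Y_U$ is contractible.

By Proposition 2.1(b), $\mathcal Y_U$ is a directed union of the subcomplexes $\mathcal Y_U^{\le T_1}$ of cells with all vertices $\le T_1$, where $T_1\supseteq U$ is a chamber. Fix $T_1$. Since intervals are finite, we can well-order the vertices of $\mathcal Y_U^{\le T_1}$ so that larger chambers come first. We add them one at a time. The cells added with a chamber $T\ne T_1$ have the form $\langle W,T\rangle$.

Write $T_1$ as a minimal complex over $A_T$. It lies in degrees $[0,d]$, with top degree $d\ge1$. Let $W_0\supseteq U$ be the set of summands of its degree zero term. We use the following observation. If a minimal complex $Z$ has top degree $d'$, and its top term has a summand in $W_0$, then $\operatorname{Hom}^{d'}(T_1,Z)\ne0$. Indeed, the identity of that summand gives a chain map, and null-homotopic maps between minimal complexes are radical.

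Taking $Z=T_1$ shows that $W_0\ne T$. Taking $Z=P^+$ for $P\in W_0$ shows that the right mutation of $T$ at $P$ is not $\le T_1$. So $\langle W,T\rangle$ can be added only if $W\supseteq W_0$.

Conversely, let $W\supseteq W_0$, and let $T'$ be a chamber of $\operatorname{Ap}(W,T)$. The complex $T_1$ is built from $\operatorname{add}W$ and $\operatorname{add}T[-k]$ with $k\geq1$. The functor $\operatorname{Hom}^{>0}(-,T')$ vanishes on these, so $T'\le T_1$.

The new cells are therefore exactly the faces containing $T$ of the polytope $\langle W_0,T\rangle$, which has positive dimension. This polytope is attached along the union of its faces not containing $T$, which is contractible. So no step changes the homotopy type, and $\mathcal Y_U^{\le T_1}$ is contractible. ∎

Since $J$ was arbitrary, Theorem 6.1 shows that every restriction of an affine ADE reflection arrangement to a flat is aspherical.

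## 7. Proofs of Theorems A and B

We return to the notation of §1, so $\mathcal D$ again refers to $\Lambda$. We use the following known results.

**(G1)** In case (F), a generic $g$ in the maximal ideal of $R$ gives $\Lambda/g\cong A=e\Pi e$. Here $J$ is the set of curves contracted on the general hyperplane section, and the arrangement of §2 is the arrangement of the flop [W, IW]. The algebra $\Lambda$ is torsion-free over the domain $R$. In case (K), $\Lambda=A=\Pi$.

**(G2)** The equivalence $\Phi_\gamma$ is the composite of the mutation functors along an edge loop representing $\gamma$. Thus $\Phi_\gamma^{-1}(\Lambda)$ is obtained by mutating $\Lambda$ along that loop [IW, HW2].

**(G3)** Let $\operatorname{Stab}_1\subset\operatorname{Stab}\mathcal D$ be defined by $Z(\delta)=\sqrt{-1}$. The points of $\operatorname{Stab}_1$ with heart $\mathcal A_T$, for $T$ an iterated mutation of $\Lambda$, all lie in one component $\operatorname{Stab}_1^\circ$. This component is a regular covering of $\mathcal M$, on which $\pi_1(\mathcal M)$ acts through the functors $\Phi_\gamma$ [Br, HW2].

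**(G4)** In case (F), the group of $R$-linear Fourier–Mukai autoequivalences of $\mathcal D$ preserving $\operatorname{Stab}_1^\circ$ is $\{\Phi_\gamma\}\rtimes\operatorname{Pic}X$ [HW2].

### Passing to the hyperplane section

Assume case (F). Write $\bar P=P\otimes^{\mathbf L}_\Lambda A$, and let $i_*$ be restriction of scalars along $\Lambda\to A$. For perfect $P,Q$ there is an exact sequence
$$\operatorname{Hom}^k(P,Q)\xrightarrow{g}\operatorname{Hom}^k(P,Q)\to\operatorname{Hom}^k(\bar P,\bar Q)\to\operatorname{Hom}^{k+1}(P,Q).$$
So if $T$ is basic silting, then $\bar T$ is basic silting and $\operatorname{End}\bar T=(\operatorname{End}T)/g$. Reduction therefore preserves minimal approximations and commutes with mutation. By Nakayama's lemma, $T$ is tilting if $\bar T$ is.

In particular every chamber of $A$ is $\bar T$ for an iterated mutation $T$ of $\Lambda$, and all such $T$ are tilting. By adjunction, $i_*$ sends $\mathcal A_{\bar T}$ into $\mathcal A_T$, and sends simples to simples.

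**Lemma 7.1.** *Let $F\in\mathcal D$ be a semibrick with $\operatorname{End}F=\mathbb C^r$. Then $F\cong i_*F'$ for a semibrick $F'$ over $A$ with $\operatorname{End}F'=\mathbb C^r$. If $F$ is connected, so is $F'$.*

*Proof.* We construct $F'$ one summand at a time, so first let $F$ be a brick. Take a projective resolution $P$ of $F$, and put $\mathcal E=\tau^{\le0}\operatorname{End}^\bullet_\Lambda(P)$. This is a dg $\mathbb C[g]$-algebra, and $\mathcal E\to H^0\mathcal E=\mathbb C$ is a quasi-isomorphism. The element $g$ acts nilpotently on $F$, so it maps to zero in $H^0\mathcal E$.

Since $\Lambda$ is flat over $\mathbb C[g]$, the map
$$\mathcal E^{\rm op}\otimes_{\mathbb C[g]}\Lambda\to\Lambda/g=A$$
is a quasi-isomorphism of dg algebras under $\Lambda$. The complex $P$ is a dg module over the source, so it is quasi-isomorphic to the restriction of a complex $F'$ of $A$-modules. Thus $F\cong i_*F'$.

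For complexes $F',G'$ over $A$, the triangle $F'[1]\to\overline{i_*F'}\to F'$ gives an exact sequence
$$\operatorname{Hom}_A^{k-2}(F',G')\to\operatorname{Hom}_A^k(F',G')\to\operatorname{Hom}_\Lambda^k(i_*F',i_*G')\to\operatorname{Hom}_A^{k-1}(F',G').$$
Take $G'=F'$, where $F'$ is now the sum of the $r$ complexes just constructed. Ascending induction on $k$ gives $\operatorname{Hom}^{<0}(F',F')=0$, and shows that $\operatorname{End}F'\to\operatorname{End}F$ is injective. Its image contains the $r$ idempotents, so it is bijective. The sequence also shows that $i_*$ preserves orthogonality, which gives the last claim. ∎

Hence Theorem 5.3, for semibricks with endomorphism algebra $\mathbb C^r$, and Corollary 5.4 both hold over $\Lambda$.

### Proof of Theorem A

**(1) and (2).** Asphericity is part of Theorem 6.1. If $\Phi_\gamma$ preserves the standard heart, then $\Phi_\gamma^{-1}(\Lambda)\cong\Lambda$. By (G2), and by reduction modulo $g$ in case (F), mutating $A$ along $\gamma$ returns to $A$. By Theorem 6.1, $\gamma=1$.

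In case (K), a braid preserving the standard heart fixes the alcove of $\Pi$. It is therefore pure, and hence trivial.

**(3).** Let $\mathcal B$ be a finite-length heart. Its simples form a basis of $K_0(\mathcal D)$, so their sum $F$ is a semibrick with $\operatorname{End}F=\mathbb C^{n+1}$. It is connected, since it generates $\mathcal D$ and $\Lambda$ is indecomposable as a ring. So $F\in\mathcal A_T[k]$ for an iterated mutation $T$ of $\Lambda$. Then $\mathcal B\subseteq\mathcal A_T[k]$, and the two hearts are equal. Applying this to the heart of a basic silting complex shows that the complex is $T[k]$.

**(4).** This is Corollary 5.4 together with (G2). In case (K), a spherical object $F$ is a brick with $q(F)=2$, so $[F]\notin\mathbb R\delta$. Also every $\mathcal A_T$ is then a braid translate of the standard heart.

**(5).** We use a phase-gap argument, as Shimpi does for $n=1$ [Sh2]. Let $\sigma=(Z,\mathcal P)$ be locally finite. Stable objects are bricks, so by Corollary 5.4 their classes lie in finitely many cosets of $\mathbb Z\delta$. Their central charges are nonzero and lie in finitely many cosets of $\mathbb ZZ(\delta)$. These charges are therefore bounded away from zero, and their directions can accumulate only at $\pm Z(\delta)$.

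After rotating $\sigma$, there is thus an $\epsilon>0$ with $|\operatorname{Im}Z|\ge\epsilon$ on all stable objects. Every nonzero object of $\mathcal P(0,1]$ then has $\operatorname{Im}Z\ge\epsilon$, so this heart has finite length. By (3), after a shift it is $\mathcal A_T$ for an iterated mutation $T$ of $\Lambda$.

The stability conditions with heart $\mathcal A_T$ form a connected set, which meets $\operatorname{Stab}_1^\circ$. So $\operatorname{Stab}\mathcal D$ is connected. Also $Z(\delta)\ne0$ everywhere, since $\delta$ is a positive combination of the simples of $\mathcal A_T$. Hence the action map
$$\mathbb C\times\operatorname{Stab}_1\to\operatorname{Stab}\mathcal D$$
is a regular covering with group $\mathbb Z$, which acts on the second factor by even shifts.

Suppose $[2k]$ preserves $\operatorname{Stab}_1^\circ$. It fixes central charges, so by (G3) we have $\mathcal A_\Lambda[2k]=\Phi_\gamma(\mathcal A_\Lambda)$ for some $\gamma$. Then $A[2k]$ is a chamber, and $k=0$ by Proposition 2.1(a). Therefore $\mathbb C\times\operatorname{Stab}_1^\circ\cong\operatorname{Stab}\mathcal D$. By (1) and (G3), $\operatorname{Stab}_1^\circ$ is the universal cover of $\mathcal M$. It is contractible by (2).

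**(6).** Let $\Psi$ be an $R$-linear Fourier–Mukai autoequivalence. By (3), after a shift it sends the standard heart to $\mathcal A_T$ for an iterated mutation $T$ of $\Lambda$.

The classes of bricks form an infinite set contained in finitely many cosets of $\mathbb Z\delta$, and $\Psi$ permutes them. So $\Psi$ preserves the line $\mathbb R\delta$, and $\Psi\delta=\pm\delta$. The sign is positive, since $\delta$ is a positive class in both hearts. Thus $\Psi$ preserves $\operatorname{Stab}_1$, and hence $\operatorname{Stab}_1^\circ$.

No nonzero shift preserves $\operatorname{Stab}_1^\circ$: odd shifts negate $Z(\delta)$, and even shifts were treated above. Shifts are central, so (G4) and (1) give the result. ∎

### Proof of Theorem B

Let $\mathcal D_k\subset D^b(\operatorname{coh}Y)$ be the subcategory supported on the $k$th exceptional fibre. It is the category $\mathcal D$ of the corresponding complete local contraction. By [N, Proposition 5.3 and the proof of Theorem 8.3], the generators of $\pi_1(\mathcal M_k)$ act on $\mathcal D_k$ by the complete local monodromy functors. The generators of the other factors restrict to the identity near that fibre.

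If $(\gamma_1,\dots,\gamma_t)$ acts trivially, then each $\Phi_{\gamma_k}$ preserves the standard heart of $\mathcal D_k$. By Theorem A(1), every $\gamma_k$ is trivial. ∎
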